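\documentclass[reqno,11pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{mathrsfs}
\usepackage{cite}

\newcommand{\dom}{\mathop{\boldsymbol d}}
\newcommand{\ran}{\mathop{\boldsymbol r}}
\newcommand{\supp}{\mathop{\mathrm{supp}}}
\newcommand{\inv}{^{-1}}
\newcommand{\p}{\varphi}
\newcommand{\Alt}{\mathsf A}
\newcommand{\Sym}{\mathfrak S}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\numberwithin{equation}{section}

\title[Prime ideals for simple groups]{Prime ideals of group algebras of simple groups: \'etale groupoid algebras and a problem of Kaplansky}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We describe the prime ideals of the group algebra, over any field, of the simple group attached by Nekrashevych to a minimal effective ample groupoid. The non-zero ones correspond bijectively to the prime ideals of the algebras of the symmetric powers of the groupoid, and they form a single chain if the groupoid is Hausdorff. In characteristic zero we find all ideals for Thompson's group $V$ and for the simple amenable groups of Juschenko and Monod. We also give finitely generated solutions to Kaplansky's problem on simple augmentation ideals: every countable group embeds in a two-generated group whose group algebra, over every field, has no non-zero proper ideal other than the augmentation ideal.
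\end{abstract}

\maketitle

\section{Introduction}
The algebras of ample groupoids, introduced in~\cite{St10}, include group algebras, inverse semigroup algebras and Leavitt path algebras. Their simplicity, primitivity and primeness were studied in~\cite{BCFS,St16,StSz,St19}. For an effective Hausdorff groupoid each of these properties is dynamical. In the presence of isotropy, Steinberg's criteria~\cite{St16,St19} pass the question on to group algebras. There Connell's theorem~\cite{Connell} decides whether the zero ideal is prime, but it says nothing about the other prime ideals.

The whole prime spectrum of a group algebra is understood for few infinite groups. The main cases are polycyclic groups~\cite{Roseblade}, the finitary symmetric group~\cite{FL}, and the simple locally finite groups covered by a program of Zalesskii~\cite{Zal91,Zal95,LP}. That program grew out of a problem of Kaplansky: for which groups is the augmentation ideal the only non-zero proper ideal of the group algebra? Infinite examples, including all algebraically closed groups, were found by Bonvallet, Hartley, Passman and Smith~\cite{BHPS}, and locally finite ones are surveyed in~\cite{Zal95}. We have found no finitely generated infinite example in the literature. Nor have we found a finitely generated infinite simple group for which the prime spectrum has been determined. This paper supplies both.

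Our first result uses groupoid algebras to solve the problem for groups, reversing the usual direction. Let $\mathscr G$ be a minimal effective ample groupoid whose unit space is a Cantor set, and let $G=\Alt(\mathscr G)$ be its alternating full group~\cite{Nek}. This group is simple and is often finitely generated. For a field $K$, we prove that $KG$ is primitive and that there is a bijection
\[\mathrm{Spec}(KG)\setminus\{0\}\longleftrightarrow\coprod_{k\geq 0}\mathrm{Spec}(K\mathscr G^{[k]}),\]
where $\mathscr G^{[k]}$ is the groupoid of $k$-point configurations. The unfaithful simple modules correspond in the same way (Theorem~\ref{t:spectrum}).

If $\mathscr G$ is Hausdorff, then the non-zero prime ideals are exactly the kernels $P_0\supsetneq P_1\supsetneq\cdots$ of the natural maps $KG\to(K\mathscr G)^{\otimes k}$, and every non-zero proper ideal lies between $P_k^{k+1}$ and $P_k$ for some $k$ (Theorem~\ref{t:hausdorff}). In characteristic zero, a flatness condition shows that there are no other non-zero proper ideals (Theorem~\ref{t:chain}). This condition holds for Thompson's group $V$ and for the groups of Juschenko and Monod~\cite{JM}.

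The closest earlier results concern diagonal limits of finite alternating groups~\cite{Zal91,LP}, where the representation theory of finite groups is available. Our chain parallels Matte Bon's classification of the confined subgroups of $\Alt(\mathscr G)$ by finite subsets of the unit space~\cite{MatteBon}. Primitivity of group algebras is known for large classes of non-amenable groups~\cite{AD,Flores}; our groups may be amenable.

Our second result answers the existence question for finitely generated groups in Kaplansky's problem. Every non-cyclic torsion-free hyperbolic group has a quotient $G$, containing any prescribed countable group, such that the augmentation ideal is the only non-zero proper ideal of $KG$ for every field $K$. In fact, we determine the ideals of $RG$ for every ring $R$ (Theorem~\ref{t:kaplansky}). Both results begin by isolating one term of an element of an ideal through two-sided multiplication. For full groups this is done with commuting elements, as in~\cite{BHPS}. For the second result we replace commutation by a negatively curved square complex.

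We do not address the question, raised in~\cite{St19}, of deciding primeness for an arbitrary groupoid algebra. For non-Hausdorff $\mathscr G$ we reduce to the spectra of the algebras $K\mathscr G^{[k]}$ without computing them. Outside the setting of Theorem~\ref{t:chain} we do not list the non-prime ideals.

Section~2 collects what we need about groupoids and full groups. Section~3 treats the ideals of $K\Alt(\mathscr G)$. Section~4, which can be read independently, constructs the groups with simple augmentation ideal. The last section gives examples and consequences.

\section{Groupoids, full groups and their algebras}
Our conventions for ample groupoids are those of~\cite{St19}. In particular, the space of arrows need not be Hausdorff. Throughout, $K$ is a field.

\subsection{Groupoid algebras and corners}
The algebra $K\mathscr H$ of an ample groupoid $\mathscr H$ is spanned by the characteristic functions of the compact open bisections, which multiply as the bisections do. We use the same letter for a bisection and for its characteristic function. The following is~\cite[Prop.~3.4 and Thm.~3.5]{St16}; see also~\cite{BCFS}.

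\begin{Thm}\label{t:simple}
Let $\mathscr H$ be a minimal ample groupoid. Every non-empty compact open set of units generates $K\mathscr H$ as an ideal. If $\mathscr H$ is also effective and Hausdorff, then $K\mathscr H$ is simple.
\end{Thm}

We use some standard facts about an idempotent $e$ in a ring $A$ with local units. The map $P\mapsto ePe$ is an order isomorphism from the prime ideals of $A$ not containing $e$ to the prime ideals of $eAe$. The map $V\mapsto eV$ is a bijection from the isomorphism classes of simple modules with $eV\neq0$ to those of simple $eAe$-modules, and it is compatible with annihilators. If $AeA=A$, then $A$ and $eAe$ are Morita equivalent. In that case $Ae\otimes_{eAe}eA\cong A$, the left $eAe$-module $eA$ is flat, and $M\mapsto Me$ preserves flatness.

\subsection{Full groups}
In Sections~2 and~3, $\mathscr G$ is a minimal effective ample groupoid whose unit space $X$ is a Cantor set. All its orbits are infinite. The \emph{full group} consists of the compact open bisections with domain and range $X$. Since $\mathscr G$ is effective, this group acts faithfully on $X$, and two of its elements contain the same arrow with domain $x$ if and only if they agree near $x$.

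A \emph{$3$-cycle} with \emph{base} $W$ is an element $c$ of the full group, of order $3$, which permutes three disjoint clopen sets $W,cW,c^2W$ and fixes all other points. The union of these sets is its \emph{support}. A clopen partition of $W$ expresses $c$ as a product of commuting $3$-cycles, which we call \emph{pieces} of $c$. If $\beta\colon w\to x$ and $\gamma\colon x\to y$ are arrows with $w,x,y$ distinct, then there is a $3$-cycle containing $\beta$ and $\gamma$ with support in any given neighborhood of $\{w,x,y\}$.

The \emph{alternating full group} $G=\Alt(\mathscr G)$ is generated by the $3$-cycles. For a non-empty clopen set $U$, let $G_U$ be generated by the $3$-cycles with support in $U$; thus $G_U=\Alt(\mathscr G|_U)$. Nekrashevych proved that the alternating full group of a minimal effective groupoid over a Cantor set is simple~\cite{Nek}. So each $G_U$ is a non-abelian simple group. It contains a copy of the alternating group of degree $4$, and hence elements of orders $2$ and $3$.

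\begin{Lemma}\label{l:trans}
If the arrows $\gamma_1,\ldots,\gamma_n$ have distinct domains and distinct ranges, then some $g\in G$ contains all of them.
\end{Lemma}
\begin{proof}
If no domain is a range, take a product of $3$-cycles with disjoint supports, one containing each $\gamma_i$. In general, factor the arrows through $n$ new points and apply this case twice.
\end{proof}

For a finite set $Z\subseteq X$, let $H_Z$ be generated by the $3$-cycles whose supports miss $Z$. Note that $gH_Zg\inv=H_{gZ}$.

\begin{Lemma}\label{l:stab}
If $g\in G$ is the identity near $Z$, then $g\in H_Z$.
\end{Lemma}
\begin{proof}
It suffices to treat $Z=\{z\}$. Indeed, if $g\in H_{Z\setminus\{z\}}$, then $g\in G_U$ for a clopen set $U$ with $U\cap Z=\{z\}$, and we may apply the one-point case to $\mathscr G|_U$.

We first claim that $cH_x=c'H_x$ whenever the $3$-cycles $c,c'$ contain the same arrow $\gamma\colon x\to y$ with $y\neq x$. By comparing both with a third $3$-cycle, we may assume that $c^2x\neq c'^2x$. The cosets are unchanged if $c,c'$ are replaced by their pieces with base a small neighborhood $W$ of $x$. These pieces act as $(1\,2\,3)$ and $(1\,2\,4)$ on the four disjoint copies $W,cW,c^2W,c'^2W$ of $W$. So $c\inv c'$ is a $3$-cycle on the last three copies, proving the claim. Write $s(\gamma)=cH_x$.

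Now let $g=c_n\cdots c_1$ be a product of $3$-cycles that is the identity near $z$, and put $z_i=c_i\cdots c_1z$. Choose an arrow $\beta_0\colon w\to z$ with $w$ different from all of $z_0,\ldots,z_n$. Let $\gamma_i$ be the arrow of $c_i$ with domain $z_{i-1}$ and put $\beta_i=\gamma_i\beta_{i-1}$. We show that $c_is(\beta_{i-1})=s(\beta_i)$.

If $c_i$ fixes $z_{i-1}$, then $c_i\in H_{z_{i-1}}$. This group stabilizes the coset $s(\beta_{i-1})$, and $\beta_i=\beta_{i-1}$. Otherwise, choose a $3$-cycle $c$ containing $\beta_{i-1}$ and $\gamma_i$. Then $c_i\in cH_{z_{i-1}}$ by the claim, and $c^2$ is a $3$-cycle containing $\beta_i$. Thus $c_is(\beta_{i-1})=c^2H_w=s(\beta_i)$.

Since $\beta_n=\beta_0$, the element $g$ stabilizes $s(\beta_0)$. The stabilizer of this coset is $H_z$.
\end{proof}

\subsection{Symmetric powers}
Let $\mathscr G^{[k]}$ be the groupoid whose arrows are the $k$-element subsets of $\mathscr G$ with distinct domains and distinct ranges. Its units are the $k$-element subsets of $X$, and $\mathscr G^{[0]}$ is a point. It is an ample groupoid. A basis of compact open bisections is given by the sets
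\[\{\{\gamma_1,\ldots,\gamma_k\}\mid\gamma_i\in b_i\},\]
where the $b_i$ are compact open bisections with disjoint domains and disjoint ranges.

\begin{Lemma}\label{l:power}
The groupoid $\mathscr G^{[k]}$ is minimal and effective. It is Hausdorff if $\mathscr G$ is.
\end{Lemma}
\begin{proof}
Minimality is checked one point at a time. The arrow space is the quotient of an open subset of $\mathscr G^k$ by the symmetric group $\Sym_k$, which gives the last assertion. Suppose that a basic bisection consists of isotropy. Then $b_ix_i\in\{x_1,\ldots,x_k\}$ for all choices of $x_j\in\dom(b_j)$. As $X$ has no isolated points, we can vary the $x_j$ with $j\neq i$ to see that $b_ix_i=x_i$. So each $b_i$ consists of units.
\end{proof}

Put $S=K\mathscr G$ and regard $S^{\otimes k}=K\mathscr G^k$ as an algebra of functions on $\mathscr G^k$. For $\p_1,\ldots,\p_k\in S$, write
\[\langle\p_i\rangle=\sum_{\tau\in\Sym_k}\p_{\tau(1)}\otimes\cdots\otimes\p_{\tau(k)}.\]
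Then
\begin{equation}\label{eq:bracket}
\langle\p_i\rangle\langle\psi_i\rangle=\sum_{\tau\in\Sym_k}\langle\p_i\psi_{\tau(i)}\rangle.
\end{equation}
Pulling back functions identifies $K\mathscr G^{[k]}$ with the subalgebra $\mathcal A_k\subseteq S^{\otimes k}$ spanned by the elements $\langle b_i\rangle$, where the $b_i$ have disjoint domains and disjoint ranges.

\section{Prime ideals of full group algebras}
Put $R=KG$, and write $\omega(H)$ for the augmentation ideal of $KH$. For $k\geq0$ define
\[\pi_k\colon R\to S^{\otimes k},\qquad \pi_k(g)=g\otimes\cdots\otimes g,\qquad P_k=\ker\pi_k.\]
Thus $a=\sum a_gg$ lies in $P_k$ if and only if
\begin{equation}\label{eq:marginal}
\sum_{g\supseteq\{\gamma_1,\ldots,\gamma_k\}}a_g=0\quad\text{for all arrows }\gamma_1,\ldots,\gamma_k.
\end{equation}
Summing over all $\gamma_k$ with a given domain shows that $P_k\subseteq P_{k-1}$.

Let $Q_k$ be the ideal generated by the products $\omega(G_{U_0})\cdots\omega(G_{U_k})$, where $U_0,\ldots,U_k$ are disjoint non-empty clopen sets. Then $Q_0=P_0=\omega(G)$, and we put $Q_{-1}=R$.

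Suppose that $g_1,\ldots,g_n$ are supported in disjoint clopen sets and let $\delta_i=1-g_i\in S$. Then $\delta_i\delta_j=0$ for $i\neq j$, and so $\prod_{i\in J}g_i=1-\sum_{i\in J}\delta_i$ in $S$. Inclusion--exclusion yields
\begin{equation}\label{eq:product}
\pi_k\bigl((1-g_1)\cdots(1-g_n)\bigr)=\begin{cases}\langle\delta_i\rangle,&\text{if } n=k,\\ 0,&\text{if } n>k.\end{cases}
\end{equation}
In particular, $Q_k\subseteq P_k$.

\begin{Prop}\label{p:generate}
Let $U_0,\ldots,U_k$ be disjoint non-empty clopen sets and let $1\neq g_i\in G_{U_i}$. Then $(1-g_0)\cdots(1-g_k)$ generates $Q_k$ as an ideal. Moreover, $Q_k^2=Q_k$.
\end{Prop}
\begin{proof}
Let $I$ be the ideal that it generates. The elements $g\in G_{U_0}$ with $(1-g)(1-g_1)\cdots(1-g_k)\in I$ form a non-trivial normal subgroup, which is therefore all of $G_{U_0}$. Repeating this for each index gives $\omega(G_{U_0})\cdots\omega(G_{U_k})\subseteq I$.

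Let $V_0,\ldots,V_k$ be another such family. By minimality and Lemma~\ref{l:trans}, there are $h\in G$ and non-empty clopen sets $W_i\subseteq V_i$ with $hW_i\subseteq U_i$. Conjugating by $h$ gives $\omega(G_{W_0})\cdots\omega(G_{W_k})\subseteq I$, and the first paragraph now applies to the $V_i$. Finally, $\omega(G_U)^2=\omega(G_U)$ because $G_U$ is perfect.
\end{proof}

The next proof is a linear version of the commutator argument used to study normal subgroups of groups of homeomorphisms.

\begin{Prop}\label{p:contains}
Every non-zero ideal of $R$ contains $Q_k$ for some $k$.
\end{Prop}
\begin{proof}
Let $I$ be a non-zero proper ideal. Choose $a\in I$ with $a_1=1$ and write $F=\supp a=\{1,f_0,\ldots,f_k\}$. Each $f_i$ moves infinitely many points. So there are non-empty clopen sets $U_i$ such that $f_iU_i\cap U_i=\emptyset$ and the sets $FU_0,\ldots,FU_k$ are pairwise disjoint. Choose non-commuting elements $u_i,w_i\in G_{U_i}$, and define $\partial_i(b)=f_iu_if_i\inv b-bu_i$ for $b\in R$. The disjointness of supports gives
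\[\partial_0\cdots\partial_k(f)=\prod_{i=0}^k(f_iu_if_i\inv-fu_if\inv)\cdot f\qquad(f\in F).\]
This vanishes unless $f=1$. Hence $I$ contains $\prod_i(f_iu_if_i\inv-u_i)$.

The element $w_i$ commutes with every group element displayed in this product except $u_i$. Applying $b\mapsto w_ibw_i\inv-b$ for each $i$, and multiplying by the $u_i\inv$, we obtain $\prod_i(1-u_i\inv w_iu_iw_i\inv)\in I$. Proposition~\ref{p:generate} completes the proof.
\end{proof}

We now compare $P_k$ with $Q_k$. The expansion about a fixed family of arrows used below is familiar from the theory of null designs; compare~\cite{GJ}.

\begin{Prop}\label{p:nilpotent}
For $k\geq1$, both $P_kQ_{k-1}$ and $Q_{k-1}P_k$ are contained in $Q_k$. Hence $P_k^{k+1}\subseteq Q_k$ for all $k\geq0$.
\end{Prop}
\begin{proof}
Let $a\in P_k$ and let $Z\subseteq X$ be finite. We first show that
\begin{equation}\label{eq:local}
a\in Q_k+R\,\omega(H_Z).
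\end{equation}
Let $\mathcal T$ be the set of families $(\gamma_z)_{z\in Z}$ of arrows with $\dom(\gamma_z)=z$ and distinct ranges. Let $\iota\in\mathcal T$ be the family of units. By Lemmas~\ref{l:trans} and~\ref{l:stab}, $G$ is transitive on $\mathcal T$ and the stabilizer of $\iota$ is $H_Z$. So we must prove that $a\iota\in Q_k\iota$ in $K\mathcal T$.

Write $g\iota=(\gamma^g_z)$. Choose $\rho\in\mathcal T$ whose ranges lie outside the finite set $(\supp a)Z$. Viewing families as tensors, we have
\[a\iota=\sum_{Y\subseteq Z}\ \sum_ga_g\bigotimes_{z\in Y}(\gamma^g_z-\rho_z)\otimes\bigotimes_{z\in Z\setminus Y}\rho_z.\]
If $|Y|\leq k$, the inner sum vanishes by~\eqref{eq:marginal}. Suppose that $|Y|>k$ and $g\in\supp a$. For $z\in Y$, choose a $3$-cycle $c_z$ containing $\gamma_z^g\rho_z\inv$. We can arrange that the supports are disjoint and that $c_z$ fixes $\ran(\rho_{z'})$ for all $z'\neq z$. The corresponding tensor is then $\prod_{z\in Y}(c_z-1)\rho$, which lies in $Q_k\iota$. This proves~\eqref{eq:local}.

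Only finitely many generators of $H_Z$ are involved in~\eqref{eq:local}. So $Z$ has a clopen neighborhood $N\neq X$ with $a\in Q_k+R\,\omega(G_{X\setminus N})$. Therefore $a(1-c_1)\cdots(1-c_k)\in Q_k$ whenever the $c_i$ are $3$-cycles with disjoint supports inside $N$.

Now let $c_1,\ldots,c_k$ be arbitrary $3$-cycles with disjoint supports, with bases $W_1,\ldots,W_k$. For each $(x_i)\in\prod W_i$, apply the previous paragraph to the union $Z$ of the sets $\{x_i,c_ix_i,c_i^2x_i\}$. By compactness, we can partition each $W_i$ so that $a\prod(1-c_i')\in Q_k$ for every choice of a piece $c_i'$ of each $c_i$. The identity $1-gh=(1-g)+(1-h)g$, valid for commuting $g,h$, shows that $\prod(1-c_i)$ lies in the right ideal generated by these products. Thus $a\prod(1-c_i)\in Q_k$.

As $P_k$ is an ideal, it follows that $P_kQ_{k-1}\subseteq Q_k$. The anti-automorphism $g\mapsto g\inv$ gives the other inclusion. Finally, $P_k^{k+1}\subseteq P_kP_{k-1}^k\subseteq P_kQ_{k-1}\subseteq Q_k$ by induction.
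\end{proof}

The next proposition links $R$ with the groupoid algebra $\mathcal A_k$. Observe that $\mathcal A_k$ is stable under multiplication by $\pi_k(R)$ on either side.

\begin{Prop}\label{p:morita}
Let $k\geq1$, and put $\pi=\pi_k$, $\mathcal A=\mathcal A_k$ and $B=\pi(Q_{k-1})$.
\begin{enumerate}
\item $B\subseteq\mathcal A$ and $\mathcal AB\mathcal A=\mathcal A$.
\item $B\mathcal AB\subseteq B$.
\item If $a\in R\setminus P_k$, then $B\pi(a)B\neq0$.
\end{enumerate}
\end{Prop}
\begin{proof}
We consider products $d=\prod_{i=1}^k(1-c_i)$ and $d'=\prod_{i=1}^k(1-c_i')$, each formed from $3$-cycles with disjoint supports. By~\eqref{eq:product}, $\pi(d)=\langle\delta_i\rangle$ and $\pi(d')=\langle\delta_i'\rangle$, where $\delta_i=1-c_i$ and $\delta_i'=1-c_i'$. The set of such products is closed under conjugation, so it generates $Q_{k-1}$ both as a left and as a right ideal.

For (1), note that $\langle\delta_i\rangle\in\mathcal A$. If $W_i$ is a base of $c_i$, then $\langle W_i\rangle\langle\delta_i\rangle\langle W_i\rangle=\langle W_i\rangle$. This element generates $\mathcal A$ by Theorem~\ref{t:simple} and Lemma~\ref{l:power}.

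For (2), let $\gamma_i\colon x_i\to y_i$, for $1\leq i\leq k$, have distinct domains and distinct ranges. By compactness, it suffices to show that $\pi(d')\langle b_i\rangle\pi(d)\in B$ whenever the bisections $b_i$ lie in sufficiently small neighborhoods of the $\gamma_i$. By~\eqref{eq:bracket}, the product is zero unless, after renumbering, $x_i$ is in the support of $c_i$ and $y_i$ is in the support of $c_i'$ for all $i$. In that case it equals $\langle\delta_i'b_i\delta_i\rangle$.

Use Lemma~\ref{l:trans} to choose $g\in G$ which contains the $\gamma_i$ and sends the points $c_i^{\pm1}x_i$ outside the finite set $\{y_j,c_j'y_j,c_j'^2y_j\mid 1\leq j\leq k\}$. Take the neighborhoods inside $g$. Replace $c_i$ and $c_i'$ by their pieces with bases $\dom(b_i)$ and $\ran(b_i)$; this does not change $\delta_i'b_i\delta_i$. If the neighborhoods are small enough, the only arrows of $g$ from the support of some $c_i$ to the support of some $c_j'$ are now those in $b_1\cup\cdots\cup b_k$. Hence $\delta_j'g\delta_i$ is $\delta_i'b_i\delta_i$ if $j=i$, and is $0$ otherwise. So $\langle\delta_i'b_i\delta_i\rangle=\pi(d'gd)\in B$, where $d,d'$ are formed from the pieces.

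For (3), choose arrows $\gamma_i\colon x_i\to y_i$ at which $\pi(a)$ is non-zero. We may take the $x_i$ distinct: discard repeated arrows, and then add arrows with new domains while keeping the sum in~\eqref{eq:marginal} non-zero. The $y_i$ are then distinct as well. Choose $c_i$ moving $x_i$ and $c_i'$ moving $y_i$. Since orbits are infinite, we can arrange that
\[gc_ix_i\neq y_i,\qquad c_i'gx_i\neq y_i,\qquad c_i'gc_ix_i\neq y_i\qquad(g\in\supp a).\]
Then $\delta_i'g\delta_i$ and $g$ take the same value at $\gamma_i$. Consequently $\pi(d'ad)$ and $\pi(a)$ take the same non-zero value at $(\gamma_1,\ldots,\gamma_k)$.
\end{proof}

Fix disjoint non-empty clopen sets $U_1,U_2,\ldots$, and elements $u_i\in G_{U_i}$ of prime order $m$ invertible in $K$. Put
\[\epsilon_i=1-\frac1m\sum_{j=0}^{m-1}u_i^j,\qquad e_k=\epsilon_1\cdots\epsilon_k,\qquad E_k=\pi_k(e_k).\]
The $e_k$ form a decreasing sequence of idempotents. By~\eqref{eq:product}, $E_k=\langle\bar\epsilon_i\rangle\neq0$, where $\bar\epsilon_i$ is the image of $\epsilon_i$ in $S$. Since $(1-u_i)\epsilon_i=1-u_i$, Proposition~\ref{p:generate} gives $Re_kR=Q_{k-1}$. So Proposition~\ref{p:morita} implies that
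\begin{equation}\label{eq:corner}
E_k\pi_k(R)E_k=E_k\mathcal A_kE_k\quad\text{and}\quad\mathcal A_kE_k\mathcal A_k=\mathcal A_k.
\end{equation}

By Proposition~\ref{p:contains}, we may define the \emph{level} of a non-zero proper ideal to be the least $k\geq0$ for which it contains $Q_k$. Here is our first main result.

\begin{Thm}\label{t:spectrum}
Let $\mathscr G$ be a minimal effective ample groupoid whose unit space is a Cantor set, let $G=\Alt(\mathscr G)$ and let $K$ be a field.
\begin{enumerate}
\item The algebra $KG$ is primitive.
\item For each $k\geq0$, the prime ideals of $KG$ of level $k$ are in order-preserving bijection with the prime ideals of $K\mathscr G^{[k]}$. Primitive ideals correspond to primitive ideals.
\item The isomorphism classes of simple $KG$-modules whose annihilator has level $k$ are in bijection with those of simple $K\mathscr G^{[k]}$-modules.
\end{enumerate}
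\end{Thm}
\begin{proof}
The left ideals $R(1-e_k)$ form an increasing chain of proper left ideals, so they lie in a maximal left ideal $L$. Every $e_k$ fixes the generator of the simple module $R/L$. Hence no $Q_k$ annihilates this module, and it is faithful by Proposition~\ref{p:contains}. This proves (1).

The case $k=0$ of (2) and (3) is clear, so let $k\geq1$. By Proposition~\ref{p:nilpotent}, a prime ideal has level $k$ exactly when it contains $P_k$ and does not contain $e_k$. These ideals correspond to the prime ideals of the corner $E_k\pi_k(R)E_k$. By~\eqref{eq:corner}, this ring is also a full corner of $\mathcal A_k\cong K\mathscr G^{[k]}$. The same two steps apply to simple modules.
\end{proof}

For Hausdorff groupoids the answer is explicit.

\begin{Thm}\label{t:hausdorff}
Suppose, in addition, that $\mathscr G$ is Hausdorff. Then the non-zero prime ideals of $KG$ are exactly
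\[P_0\supsetneq P_1\supsetneq P_2\supsetneq\cdots,\]
and all of them are primitive. Every non-zero proper ideal $I$ of level $k$ satisfies $P_k^{k+1}\subseteq Q_k\subseteq I\subseteq P_k$.
\end{Thm}
\begin{proof}
Only the last inclusion needs proof in the final statement. It is clear for $k=0$, since $Q_0=P_0$ is maximal. Let $k\geq1$ and suppose that $I\not\subseteq P_k$. Proposition~\ref{p:morita}(3) gives $E_k\pi_k(I)E_k\neq0$. This is an ideal of $E_k\mathcal A_kE_k$, which is simple by Theorem~\ref{t:simple} and Lemma~\ref{l:power}. So $E_k\in\pi_k(I)$, and therefore $Q_{k-1}\subseteq I+P_k$. Then
\[Q_{k-1}=Q_{k-1}^2\subseteq I+P_kQ_{k-1}\subseteq I+Q_k=I,\]
contradicting the definition of the level.

It follows that a prime ideal of level $k$ equals $P_k$. There is a primitive ideal of each level by Theorem~\ref{t:spectrum}, because $\mathcal A_k$ has a simple module. The chain is strict since $e_k\in P_{k-1}\setminus P_k$.
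\end{proof}

To find all ideals, it remains to decide whether $Q_k=P_k$. Let $C=C(X,K)$ be the algebra of locally constant functions, and define $\sigma\colon S\to C$ by $\sigma(\p)(x)=\sum_{\dom(\gamma)=x}\p(\gamma)$. The kernel of $\sigma$ is a right ideal, so $C$ becomes a right $S$-module.

\begin{Thm}\label{t:chain}
Suppose that $\mathscr G$ is Hausdorff, that $K$ has characteristic zero and that $\ker\sigma$ is a flat right $K\mathscr G$-module. Then $P_0,P_1,P_2,\ldots$ are the only non-zero proper ideals of $KG$.
\end{Thm}
\begin{proof}
By Theorem~\ref{t:hausdorff} and induction, it suffices to prove that $\pi_k$ is injective on $Q_{k-1}/Q_k$ for $k\geq1$. Put $T=S^{\otimes k}$ and $\Lambda=E\mathcal AE$, omitting the subscript $k$ from $e,E,\pi,\mathcal A$, and let $B=\pi(Q_{k-1})$.

\emph{Step 1: a flat $T$-module.} For $J\subseteq\{1,\ldots,k\}$, let $L_J\subseteq S^{\otimes J}$ be spanned by the tensor products of bisections with disjoint ranges. It is a directed union of right ideals generated by idempotents, and so is flat. Let $M_J$ be the tensor product of $L_J$ with a copy of $C$ in each position outside $J$. This is a right $T$-module of flat dimension at most $k-|J|$. Applying $\sigma$ in one position at a time, with the usual signs, gives a complex
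\[M^0\to M^1\to\cdots\to M^k\to0,\qquad M^j=\bigoplus_{|J|=k-j}M_J.\]
Let $M\subseteq T$ be the kernel of the first map. We show that the complex is exact in positive degrees.

This can be checked on stalks over $X^k$. The stalk of $M_J$ at $(x_1,\ldots,x_k)$ has as a basis the families $(\gamma_i)_{i\in J}$ with $\dom(\gamma_i)=x_i$ and distinct ranges. The maps delete one entry. Given a finite set $\Phi$ of arrows, choose arrows $\rho_i$ with domain $x_i$ whose ranges are distinct and outside $\ran(\Phi)$. Consider the subcomplex spanned by the families whose $i$-th entry, when present, lies in $\Phi\cup\{\rho_i\}$. Change basis by replacing each entry $\gamma_i\in\Phi$ with $\rho_i-\gamma_i$. The subcomplex becomes a direct sum indexed by the families $(\gamma_i)_{i\in D}$ in $\Phi$ with distinct ranges. The corresponding summand is the tensor product of the exact complexes $K\rho_i\to K$ for $i\notin D$. It is exact unless $D=\{1,\ldots,k\}$, in which case it is spanned by $\bigotimes(\rho_i-\gamma_i)$ in degree zero.

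This proves exactness. Since $M^j$ has flat dimension at most $j$, dimension shifting shows that $M$ is flat. The description of the stalks also shows that $M$ is spanned by the elements
\begin{equation}\label{eq:cube}
(1-c_1)b_1\otimes\cdots\otimes(1-c_k)b_k,
\end{equation}
where the $c_i$ are $3$-cycles with disjoint supports and $\ran(b_i)$ lies in the support of $c_i$.

\emph{Step 2: $BE$ is a flat right $\Lambda$-module.} By~\eqref{eq:corner}, $TET$ contains a non-empty compact open subset of $X^k$. Since $\mathscr G^k$ is minimal, $TET=T$. So $ME$ is flat over $ETE$.

The idempotent $E$ is the sum of the $k!$ orthogonal idempotents $E_\tau=\bar\epsilon_{\tau(1)}\otimes\cdots\otimes\bar\epsilon_{\tau(k)}$, which $\Sym_k$ permutes freely. Symmetrization shows that $(ETE)^{\Sym_k}=\Lambda$ and that $E_\tau TE\cong\Lambda$ as right $\Lambda$-modules. Thus $ETE$ is free over $\Lambda$, and $ME$ is flat over $\Lambda$. In characteristic zero, $(ME)^{\Sym_k}$ is a direct summand of $ME$, and so is flat.

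We have $B\subseteq M^{\Sym_k}$ by~\eqref{eq:product}. Conversely, multiplying~\eqref{eq:cube} by $E$ and symmetrizing gives $\pi(\prod(1-c_i))\langle b_i\rangle E$. Here $\langle b_i\rangle E\in\mathcal A$, so this element belongs to $B\mathcal AE\subseteq BE$ by Proposition~\ref{p:morita}. Hence $(ME)^{\Sym_k}=BE$.

\emph{Step 3: injectivity.} Put $\bar R=R/Q_k$. By Proposition~\ref{p:nilpotent}, $\pi$ identifies $\bar Re$, $e\bar R$ and $e\bar Re$ with $BE$, $EB$ and $\Lambda$. So multiplication gives a surjection $BE\otimes_\Lambda EB\to\bar Re\bar R=Q_{k-1}/Q_k$. Its composite with $\pi$ is
\[BE\otimes_\Lambda EB\to BE\otimes_\Lambda E\mathcal A\to\mathcal AE\otimes_\Lambda E\mathcal A\cong\mathcal A.\]
The first map is injective by Step~2, and the second because $E\mathcal A$ is flat. Thus $\pi$ is injective on $Q_{k-1}/Q_k$.
\end{proof}

\section{Groups with simple augmentation ideal}
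We recall a theorem of Osin. Let $H$ be hyperbolic relative to a subgroup $C$. An element is \emph{hyperbolic} if it is not conjugate into $C$. For a hyperbolic element $f$ of infinite order, $E_H(f)$ consists of those $x$ with $xf^nx\inv=f^{\pm n}$ for some $n\geq1$. A subgroup is \emph{suitable} if it contains hyperbolic elements $f,g$ of infinite order such that no non-trivial powers of $f$ and $g$ are conjugate in $H$ and $E_H(f)\cap E_H(g)=1$. The following is a case of~\cite[Thm.~2.4]{Osin}.

\begin{Thm}[Osin]\label{t:osin}
Let $H$ be finitely generated and hyperbolic relative to $C$, and let $H_0$ be a suitable subgroup. There is an epimorphism $H\to\bar H$ that is injective on $C$ and maps $H_0$ onto $\bar H$, such that $\bar H$ is hyperbolic relative to $C$ and is a suitable subgroup of itself. If $H$ is torsion-free, then so is $\bar H$.
\end{Thm}

Let $F$ be a finite subset of a group $H$, with $1\in F$, and let $h\in H\setminus F$. We say that $H$ \emph{isolates} $(F,h)$ if there are $x,y\in H$, finitely many elements $x_v,y_v\in H$ and signs $\varepsilon_v=\pm1$ such that, in $\mathbb ZH$,
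\begin{equation}\label{eq:isolate}
\sum_v\varepsilon_vx_vfy_v=\begin{cases}x(h-1)y,&\text{if } f=1,\\ 0,&\text{if } f\in F\setminus\{1\}.\end{cases}
\end{equation}
These identities persist in overgroups and in quotients. The next proposition shows that they can be imposed without losing negative curvature. The angle count in its proof is an instance of the weight test for relative presentations~\cite{BP}.

\begin{Prop}\label{p:square}
Let $H$ be an infinite finitely generated group and let $F,h$ be as above. Then $H$ is a malnormal subgroup of a finitely generated group $H'$ which is hyperbolic relative to $H$ and isolates $(F,h)$. If $H$ is torsion-free, then so is $H'$.
\end{Prop}
\begin{proof}
Write $F=\{f_1,\ldots,f_n\}$ with $f_1=1$. Let $\Gamma$ be the bipartite graph with vertex set $\{+,-\}\times\mathbb Z/2^{n+2}\mathbb Z$ and an edge of color $j$ from $(+,i)$ to $(-,i+2^j)$, for all $i$ and $1\leq j\leq n$. The edges of each color form a perfect matching. There are no multiple edges. There are no $4$-cycles either, since $2^a+2^c\equiv2^b+2^d$ forces $\{a,c\}=\{b,d\}$. So $\Gamma$ has girth at least $6$.

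If $v$ is an endpoint of an edge $e$ of color $j$, put $\ell(v,e)=f_j$, with one exception: for one edge $e_0$ of color $1$, with negative endpoint $v_0$, put $\ell(v_0,e_0)=h$. The labels at each vertex are distinct. Let $H'$ be generated by $H$ and by letters $x_v,y_v$, one pair for each vertex, subject to $x_{v_0}=y_{v_0}=1$ and
\[x_v\,\ell(v,e)\,y_v=x_w\,\ell(w,e)\,y_w\quad\text{for each edge $e$ with endpoints }v,w.\]
Let $\varepsilon_v$ be the sign of $v$. In the sum $\sum_v\varepsilon_vx_vf_jy_v$, the terms cancel along the edges of color $j$, except that $e_0$ contributes $h-1$ when $j=1$. Thus~\eqref{eq:isolate} holds.

Let $Y$ be the $2$-complex with vertices $p,m,q$, with edges $\xi_v\colon p\to m$ and $\eta_v\colon m\to q$ for each vertex $v$ of $\Gamma$, and with a square attached along $\xi_v\eta_v\eta_w\inv\xi_w\inv$ for each edge $e=vw$. Make $Y$ a complex of groups, with group $H$ at $m$ and trivial groups elsewhere, twisting the corner of the square $e$ between $\xi_v$ and $\eta_v$ by $\ell(v,e)$. Its fundamental group, computed using the spanning tree $\xi_{v_0}\cup\eta_{v_0}$, is $H'$.

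Give each square the metric of a rhombus in the hyperbolic plane, with angle $\pi/2$ at its two corners at $m$ and angle $\pi/3$ at $p$ and $q$. The links at $p$ and $q$ are copies of $\Gamma$, so their circuits have length at least $2\pi$. The link in the local development at $m$ has vertices $(g,\xi_v)$ and $(g,\eta_v)$ for $g\in H$. It has an edge from $(g,\xi_v)$ to $(g\ell(v,e),\eta_v)$ for each edge $e$ at $v$. This graph is bipartite and has no multiple edges, so its circuits also have length at least $2\pi$.

A complex of groups whose local developments satisfy this link condition is developable, and its simply connected development $\widetilde Y$ is CAT$(-1)$~\cite[Thm.~III.$\mathcal C$.4.17]{BH}. Thus $H$ embeds in $H'$, and $H'$ acts on $\widetilde Y$ with quotient $Y$. The vertices over $m$ have the conjugates of $H$ as stabilizers, and all other points have trivial stabilizer. An element fixing two vertices fixes the geodesic between them, so $H$ is malnormal. An element of finite order fixes a point, and so is conjugate into $H$.

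Each edge of $\widetilde Y$ lies in $n$ squares. Each square has angle sum $5\pi/3$, so the Gauss--Bonnet formula for reduced disc diagrams gives a linear isoperimetric inequality. These two properties imply that the $1$-skeleton is fine and hyperbolic~\cite[Sec.~4]{Bowditch}. As $H'$ acts on it with trivial edge stabilizers and finitely many orbits of edges, $H'$ is hyperbolic relative to $H$ by Bowditch's definition.
\end{proof}

We can now prove our second main result.

\begin{Thm}\label{t:kaplansky}
Let $C$ be a countable group and let $P$ be a non-cyclic torsion-free hyperbolic group. There is an infinite quotient $G$ of $P$, containing a copy of $C$, with the following property. For every ring $R$ with unit, the ideals of $RG$ are exactly the sets
\[I(\mathfrak a,\mathfrak b)=\Bigl\{\sum a_gg\ \Big|\ a_g\in\mathfrak b\text{ for all }g,\ \sum a_g\in\mathfrak a\Bigr\},\]
where $\mathfrak a\subseteq\mathfrak b$ are ideals of $R$. In particular, for every field $K$ the augmentation ideal is the only non-zero proper ideal of $KG$. If $C$ is torsion-free, then $G$ can be chosen torsion-free.
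\end{Thm}
\begin{proof}
By the Higman--Neumann--Neumann embedding theorem, we may enlarge $C$ so that it is infinite and finitely generated, preserving torsion-freeness. The group $C\ast P$ is hyperbolic relative to $C$, and $P$ is suitable in it. Theorem~\ref{t:osin} gives a quotient $G_0$ of $P$ which contains $C$, is hyperbolic relative to $C$ and is suitable in itself.

Enumerate the pairs $(F_n,h_n)$, $n\geq0$, consisting of a finite subset of $P$ containing $1$ and an element of $P$. Suppose that $G_n$ has been constructed with the properties just listed for $G_0$. If the image of $h_n$ in $G_n$ lies in the image of $F_n$, put $G_{n+1}=G_n$. Otherwise apply Proposition~\ref{p:square} to these images, obtaining $H'\supseteq G_n$.

Since $H'$ is hyperbolic relative to $G_n$, and $G_n$ is hyperbolic relative to $C$, the group $H'$ is hyperbolic relative to $C$~\cite[Cor.~1.14]{DS}. By malnormality, an element of $H'$ conjugating a non-trivial element of $G_n$ into $G_n$ belongs to $G_n$. Hence $G_n$ is suitable in $H'$. Let $G_{n+1}$ be the quotient of $H'$ given by Theorem~\ref{t:osin}. It is a quotient of $G_n$ with the same properties, and the identities~\eqref{eq:isolate} hold in it.

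Let $G$ be the direct limit of the $G_n$. It contains $C$, and it is torsion-free if $C$ is. Any pair $(F,h)$ in $G$ with $1\in F$ and $h\notin F$ is the bijective image of some $(F_n,h_n)$. Therefore $G$ isolates every such pair.

Let $I$ be an ideal of $RG$, let $a\in I$ and put $F=\supp a\cup\{1\}$. For $h\notin F$, the identities~\eqref{eq:isolate} give
\[a_1x(h-1)y=\sum_v\varepsilon_vx_vay_v\in I.\]
The set of $h$ with $a_1(h-1)\in I$ is thus a subgroup with finite complement, and so equals $G$.

Let $\mathfrak b$ be the set of coefficients of $1$ in elements of $I$. It is an ideal of $R$ containing all coefficients of all elements of $I$. We have shown that $I(0,\mathfrak b)\subseteq I\subseteq I(\mathfrak b,\mathfrak b)$. Hence $I=I(\mathfrak a,\mathfrak b)$, where $\mathfrak a$ is the image of $I$ under the augmentation. Conversely, each $I(\mathfrak a,\mathfrak b)$ is clearly an ideal.
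\end{proof}

\section{Applications}
We spell out the results for two familiar groupoids, and then return to Kaplansky's problem.

\subsection{Leavitt algebras and Thompson's group}
Let $\mathscr G$ be the graph groupoid of the graph with one vertex and two loops. It is minimal, effective and Hausdorff, and its algebra is the Leavitt algebra $L=L_K(1,2)$; see~\cite[Sec.~5]{St19}. Its full group is Thompson's group $V$~\cite{Matui15}. Since $V$ is simple and $\Alt(\mathscr G)$ is a non-trivial normal subgroup, $V=\Alt(\mathscr G)$. The ring $L$ is hereditary~\cite{AMP}, so $\ker\sigma$ is projective. Theorems~\ref{t:spectrum}, \ref{t:hausdorff} and~\ref{t:chain} give the following.

\begin{Cor}
For every field $K$, the prime ideals of $KV$ are $0$ and the kernels of the maps $KV\to L^{\otimes k}$, $g\mapsto g^{\otimes k}$, for $k\geq0$. All of them are primitive. If $K$ has characteristic zero, then $KV$ has no other proper ideals.
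\end{Cor}

\subsection{Cantor minimal systems}
Let $t$ be a minimal homeomorphism of a Cantor set $X$ and let $\mathscr G=\mathbb Z\ltimes X$. The commutator subgroup $G$ of the full group is simple~\cite{Matui06}, and so coincides with $\Alt(\mathscr G)$. It is amenable~\cite{JM}, and it is finitely generated when $t$ is a subshift~\cite{Matui06}. Here $K\mathscr G=C(X,K)\rtimes\mathbb Z$, and $\ker\sigma=(1-t)K\mathscr G$ is free of rank one. So the same three theorems apply.

\begin{Cor}
For every field $K$, the algebra $KG$ is primitive, and its non-zero prime ideals are the kernels of the maps $KG\to(C(X,K)\rtimes\mathbb Z)^{\otimes k}$ for $k\geq0$. If $K$ has characteristic zero, these are all of its non-zero proper ideals.
\end{Cor}

\subsection{Kaplansky's problem}
Taking $P$ to be free of rank two in Theorem~\ref{t:kaplansky} yields the next statement.

\begin{Cor}
Every countable group embeds in a two-generated infinite group $G$ such that the augmentation ideal is the only non-zero proper ideal of $KG$ for every field $K$. There are continuum many such groups up to isomorphism. In any non-trivial representation of such a group, over any field, the group elements act as linearly independent operators.
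\end{Cor}
\begin{proof}
There are continuum many finitely generated groups, and a countable group contains only countably many of them. This gives the second assertion. The annihilator of a non-trivial representation is a proper ideal different from the augmentation ideal, and so is zero.
\end{proof}

Choosing $P$ with Kazhdan's property (T) gives examples with property (T). We do not know whether there is a finitely presented infinite example, or a finitely generated infinite amenable one.

\end{document}
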